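# The Heat Trace of Two-dimensional Quantum Gravity

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper has two goals. The first is to prove the short-time behaviour of the averaged return probability which is assumed in the derivation of the spectral dimension $d_s=2$ in Rolf's thesis [1] and in [2]. The second is to compute its first two coefficients. For gravity coupled to matter of central charge $D<1$, on a closed surface with Euler characteristic $\chi$, volume $V$ and fixed moduli, we prove

$$
\langle \operatorname{Tr}e^{T\Delta}\rangle_V=\frac1{8\pi}\Big(1+\sqrt{\tfrac{25-D}{1-D}}\Big)\frac VT+\frac{\chi}{12}\Big(1+\frac{13-D}{\sqrt{(25-D)(1-D)}}\Big)+O\big((T/V)^\delta\big)
$$

with $\delta>0$. The first coefficient was found for planar domains by Berestycki and Wong [5]. The constant term is the quantum version of the McKean–Singer term $\chi/6$ [8]. To our knowledge neither its existence nor its value was known.

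In section 1 we define the ensemble, state the theorem and compare it with earlier work. In section 2 we express the heat trace through Brownian loops and analyse small loops. Section 3 completes the proof by a scaling argument. Section 4 treats large times and relates the constant term to the KPZ formula.

## 1. Diffusion in two-dimensional quantum gravity

### 1.1 The ensemble with fixed volume

We use the probabilistic construction of the conformal gauge [9,10]. Let $\Sigma$ be a compact connected Riemann surface with a constant curvature metric $\hat g$. Let $X$ be the free field with zero average, with law $\mathbb P$ and covariance $G$, where $-\Delta_{\hat g}G(\cdot,y)=2\pi(\delta_y-1/\mathrm{vol})$. For $0<\gamma<2$ put

$$Q=\frac2\gamma+\frac\gamma2,\qquad D=25-6Q^2,\qquad \xi(s)=\gamma Qs-\frac{\gamma^2s^2}2 .$$

We allow insertions of weights $\alpha_i<Q$ at finitely many marked points $x_i$, and define

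$$M^0=e^{\gamma\sum_i\alpha_iG(\cdot,x_i)}\lim_{\epsilon\to0}\epsilon^{\gamma^2/2}e^{\gamma X_\epsilon}\,d\mathrm{vol},\qquad N^0=M^0(\Sigma).$$

We assume the Seiberg bound for fixed volume,

$$\sigma:=\frac{\sum_i\alpha_i-Q\chi}{\gamma}>-q_*,\qquad q_*:=\min\Big\{\frac4{\gamma^2},\ \min_i\frac{2(Q-\alpha_i)}\gamma\Big\}. \tag{1}$$

The average over geometries of volume $V$ is

$$\langle F\rangle_V=\frac{\mathbb E[(N^0)^{-\sigma}F(VM^0/N^0)]}{\mathbb E[(N^0)^{-\sigma}]}.$$

On the sphere, three insertions $\alpha_i=\gamma$ fix the Möbius group and satisfy (1). This gives the ensemble of [1] for spherical topology. In higher genus no insertions are needed, and we keep the moduli fixed.

### 1.2 The return probability

For a volume measure $M$, let $\Delta_M$ be the generator of the form $\int|\nabla f|^2$ on $L^2(M)$. Let $0=\lambda_0<\lambda_1\le\dots$ be the eigenvalues of $-\Delta_M$, and put $H(t)=\langle\sum_je^{-t\lambda_j}\rangle_1$. The averaged return probability of [1] is

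$$RP'_V(T)=\frac{H(T/V)-1}{V}=\frac1T\,F(T/V),\qquad F(t)=t\,(H(t)-1).$$

In [1] it is assumed that the scaling function is positive and finite at zero and decays exponentially.

**Theorem 1.** *Under (1) there is $\delta>0$ such that, as $t\to0$,*

$$H(t)=\frac{a_0}t+a_1+O(t^\delta),$$

*where*

$$a_0=\frac1{4\pi(1-\gamma^2/4)},\qquad a_1=\frac{\chi}{6(1-\gamma^4/16)}+\sum_i\frac{\alpha_i(\alpha_i-\gamma)}{6\gamma Q(Q-\gamma)(Q-\alpha_i)} .$$

Thus $F(t)=a_0+(a_1-1)t+O(t^{1+\delta})$. Insertions of weight $\gamma$ do not contribute to $a_1$.

The value $d_s=2$ was established for the Liouville heat kernel by Rhodes and Vargas [3] and by Andres and Kajino [4]. Berestycki and Wong [5] obtained the leading term of the heat trace of a planar domain, in probability. Their constant is $2a_0$ because their generator is $\Delta/2$.

The closest result is due to Berestycki and Klein [6]. For a free field restricted to a planar domain, they show that the correction to the expected heat trace is $-t^{-1+\Delta_\partial+o(1)}$, where $\Delta_\partial$ is the KPZ exponent of the boundary. This determines the exponent of a boundary effect. Theorem 1 treats closed surfaces with the volume constraint, and gives the second term with its coefficient and a power bound on the remainder.

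### 1.3 Liouville theory: The facts we need

The *clock* $A$ of a Brownian path is its additive functional with Revuz measure $M$, that is, the integral of the regularized $e^{\gamma\phi}$ along the path [12]. Our Brownian motions have generator $\Delta$. We use the following published results.

**(F1)** [9,11] The $M^0$-mass of a nonempty open set has all negative moments, and $N^0$ has moments of order $q<q_*$. A $\hat g$-ball of radius $r$ away from the $x_i$ satisfies $\mathbb E M^0(B)^q\le Cr^{\xi(q)}$ for $0<q<4/\gamma^2$. For a ball centred at $x_i$ and small $q>0$, the exponent is $\xi(q)-\gamma\alpha_iq$.

**(F2)** [12, section 2] For planar Brownian motion in a massive free field, the clock at a fixed time has moments of order $0<q<4/\gamma^2$. The clock at the exit from a disc of radius $r\le1$ around the starting point has all negative moments, each bounded by a power of $1/r$.

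This exit time exceeds $1/2$ with probability $O(e^{-1/Cr^2})$. Hence the clock at time $1/2$ also has all negative moments. Kahane's convexity inequality [11] transfers these bounds to fields with covariance $-\log|z-z'|+O(1)$.

It is convenient to restore the zero mode. Let

$$\mathbf L=\text{const}\times e^{\gamma\sigma c}dc\otimes\mathbb P,\qquad M=e^{\gamma c}M^0,\qquad N=M(\Sigma).$$

With a suitable constant, the distribution of $(N,M/N)$ under $\mathbf L$ is the product of $N^{\sigma-1}dN$ and $\langle\cdot\rangle_1$. In a chart with $\hat g=e^{2\omega}|dz|^2$ the Liouville field is $\phi=c+X+\sum\alpha_iG(\cdot,x_i)+Q\omega$. It transforms as $\phi\circ\psi+Q\log|\psi'|$ under a change of chart [13].

**(F3)** Given the field outside a small disc, identified conformally with $\mathbb D$, the field inside is a Dirichlet free field $X^{\mathbb D}$, plus the logarithmic singularities of the insertions, plus a harmonic function.

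Indeed, shift $c$ by an average of $X$ taken outside the disc. The resulting Gaussian tilt adds a function with Laplacian $-2\pi\gamma\sigma/\mathrm{vol}$ in the disc. By Gauss–Bonnet, the smooth part of the mean then has Laplacian $2\pi(-\gamma\sigma+\sum\alpha_i-Q\chi)/\mathrm{vol}=0$. Now (F3) is the usual Markov property.

**(F4)** By Girsanov's theorem, $M(dy)\,\mathbf L(d\phi)=dy\,\mathbf L^y(d\phi)$. Here $\mathbf L^y$ is a multiple of the measure with an extra insertion $\gamma$ at $y$. Its parameters $\sigma+1$ and $\min(q_*,4/\gamma^2-1)$ again satisfy (1).

## 2. Loop representation of the heat trace

Below, $C$ and $\kappa$ are positive constants which may change from line to line. The symbols $\lesssim$ and $O$ allow a factor which is polynomial in the Mellin variable $|s|$ and depends on finitely many derivatives of the test functions.

### 2.1 Flat background metrics

Add marked points with $\alpha_i=0$ if necessary, so that there is at least one. Choose $\beta_i\in[\frac12,\frac32]$ with $\sum(1-\beta_i)=\chi$. By Troyanov's theorem [14], the conformal class contains a flat metric with cone angles $2\pi\beta_i$ at the $x_i$.

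From now on $dx$, distances and balls refer to this metric, and $d(x)$ is the distance to the marked points. We scale the metric so that the $B(x_i,10)$ are disjoint cones, and so that $B(x,r)$ is a Euclidean disc for $r\le\min(10,d(x))$.

The metric is bi-Lipschitz to a smooth one, so its heat kernel $K_u$ obeys two-sided Gaussian bounds [15]. On the infinite cone of angle $2\pi\beta$ we have Cheeger's formula [16]

$$\int\Big(K_u(x,x)-\frac1{4\pi u}\Big)dx=\frac1{12}\Big(\frac1\beta-\beta\Big).\tag{2}$$

### 2.2 The trace formula

Let $P_u^{x,y}$ be the law of the bridge of duration $u$, and put

$$\mu_x=\int_0^\infty\frac{du}u\,K_u(x,x)\,P^{x,x}_u .$$

Then $\int dx\,\mu_x$ is the Brownian loop measure [17]. We write $\mu^{\mathbb C}$ for the planar version of $\mu_x$, and $r$ for the maximal distance of a loop from its root. Almost surely, for $f\ge0$,

$$\int_0^\infty f(t)\operatorname{Tr}e^{t\Delta_M}\frac{dt}t=\int dx\,\mu_x\big(f(A)\big).\tag{3}$$

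This is the invariance of the loop measure under time changes. It is the unrooted form of the bridge decomposition of [3,5], and we recall the argument.

The kernel of $(\lambda-\Delta_M)^{-1}$ with respect to $M$ is $G_\lambda(y,y')=\int du\,K_u(y,y')P_u^{y,y'}(e^{-\lambda A})$. Write $A^2=\iint dA\,dA$ and cut the loop at the two times. This gives

$$\int dx\,\mu_x(A^2e^{-\lambda A})=\iint G_\lambda^2\,dM\,dM=\sum_j(\lambda+\lambda_j)^{-2}.$$

On functions of mean zero, $(-\Delta_M)^{-1}$ is the compression of the operator with kernel $G/2\pi$. Therefore

$$\sum_{j\ge1}\lambda_j^{-2}\lesssim\iint G^2\,dM\,dM ,\tag{4}$$

which is finite by (5) below. Uniqueness of Laplace transforms gives (3).

### 2.3 Moment bounds

Define

$$m(\rho)=\sup_xM(B(x,\rho)),\qquad N_*=\inf_xM(\Sigma\setminus B(x,1)),\qquad \Omega=\{N\ge1,\ N_*\le4\},$$

and put $\|Y\|_p=\mathbf L[|Y|^p;\Omega]^{1/p}$. A superscript $0$ denotes the value at $c=0$.

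**Lemma 1.**

*(a) There is $p_0<\infty$ such that $\mathbf L[e^{\gamma ac}Y;\Omega]\lesssim(\mathbb EY^{p_0})^{1/p_0}$ for $|a|\le\kappa$ and all $Y=Y(X)\ge0$.*

*(b) $\mathbf L[1\wedge m(\rho);\Omega]\lesssim\rho^\kappa$.*

*(c) Let $p<\infty$ and $\epsilon>0$. For all sufficiently small $\delta>0$, uniformly in $x$, $r_0\le1$ and $|a|\le\delta$,*

$$\|\mu_x(A^a;\,r_0<r\le1)\|_p+\|\mu_x(A^{-\delta};\,r>r_0)\|_p\lesssim r_0^{-2-\epsilon}.$$

*The same bounds hold for $\mathbf L^y$ with an extra factor $d(y)^{-C}$.*

**Proof:** (a) Choose $q$ with $\max(0,-\sigma)<q<q_*$. On $\Omega$ we have $1/N^0\le e^{\gamma c}\le4/N_*^0$. Insert the factor $(e^{\gamma c}N^0)^q\ge1$ and drop the lower limit. The $c$-integral is then at most $C(N^0)^q(N^0_*)^{-\sigma-a-q}$. The variable $N_*^0$ is bounded below by the smaller of the masses of two fixed distant discs. Hölder's inequality and (F1) give (a).

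(b) We claim that for small $q>0$

$$\mathbb E\,m^0(\rho)^q\lesssim\rho^{\kappa q}.\tag{5}$$

The mass within distance $2\rho^\eta$ of the marked points obeys such a bound by (F1). Cover the rest by $O(\rho^{-2})$ balls of radius $2\rho$. For $1<q'<4/\gamma^2$, their $q'$-th moments add up to $O(\rho^{\xi(q')-2-C\eta})$. Since $\xi(q')>2$, a small $\eta$ gives (5). Now use $1\wedge m\le m^a$ with small $a>0$, and apply (a).

(c) Let $A^0_u$ be the clock of Brownian motion up to time $u$, from any starting point. Given the field, its mean is $\lesssim(1+u)\sum_{j\ge0}m^0(2^{-j})$. By (5) this sum has small positive moments.

For the lower tail let $u\le1$. Except with probability $O(l^2/u)$, the path at time $u/2$ is at distance at least $2l$ from the marked points, and leaves the disc of radius $l$ around that position before time $u$. By (F2), the probability of $A^0_u<\tau$ is therefore $\lesssim l^2/u+\tau l^{-C}$. Taking $l$ to be a small power of $\tau$ gives the bound $\tau^\kappa/u$.

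For $u\ge1$ we split the path into unit pieces and use convexity. Altogether, when $p|a|$ is small, the joint $L^p$ norm of $(A_u^0)^a$ is $\lesssim u^{-C|a|}$ for $u\le1$, and $\lesssim u^a$ for $u\ge1$.

Each half of a bridge has bounded density with respect to Brownian motion, so bridges obey the same bounds. For a bridge, $r>r_0$ has probability $\lesssim e^{-r_0^2/Cu}$, and $r\le1$ has probability $\lesssim e^{-u/C}$. Apply Cauchy–Schwarz and integrate against $K_u(x,x)\,du/u$, where $K_u(x,x)\lesssim1+1/u$. Together with (a) this gives (c).

Finally consider $\mathbf L^y$. Its normalization is at most $Cd(y)^{-C}$, and the new weight $e^{\gamma^2G(\cdot,y)}$ is bounded below. Outside $B(y,d(y)/2)$ the new weight is at most $Cd(y)^{-C}$, and inside this ball the old weights are. The same proof therefore applies. ∎

### 2.4 Small loops

For $h$ harmonic on $\mathbb D$ put $\operatorname{osc}h=\sup_{|z|\le3/4}|h-h(0)|$. With the clock taken in the field $X^{\mathbb D}+h$, define

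$$I(s,h)=\mathbb E\,\mu^{\mathbb C}(A^s;\,r\le\tfrac12).$$

**Lemma 2.** *For some $\delta_0>0$, this integral converges for $1<\operatorname{Re}s\le1+\delta_0$ and continues meromorphically to $-\delta_0\le\operatorname{Re}s\le1+\delta_0$. The only pole is at $s=1$. It is simple, with residue $a_0e^{\gamma h(0)}$. Away from it,*

$$|I(s,h)|\lesssim e^{\gamma h(0)\operatorname{Re}s+C\operatorname{osc}h}.$$

*There is a number $v$, depending only on $\gamma$, such that*

$$I(0,h)=-\mu^{\mathbb C}(r>\tfrac12)+\frac v{2\pi}\big(|\nabla h(0)|^2-2\big).\tag{6}$$

**Proof:** Let $b$ be a bridge from $0$ to $0$ of duration one, and let $\hat b$ be its Brownian rescaling to radius one. Let $\nu$ be the law of $\hat b$ weighted by $|b|_\infty^2/2\pi$. The substitution $r=\sqrt u\,|b|_\infty$ shows that $\mu^{\mathbb C}$ is the distribution of $r\hat b$ under $r^{-3}dr\,\nu(d\hat b)$. The $\nu$-integral of the duration is $1/2\pi$.

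For $0\le r\le\frac12$ let $Y_r$ have covariance $-\log|z-z'|+\log|1-r^2z\bar z'|$ on $\overline{\mathbb D}$. Comparing covariances gives two identities in law, with independent summands:

$$X^{\mathbb D}(r\,\cdot)=Y_r+\mathcal N(0,\log\tfrac1r),\qquad Y_0=Y_r+g(r\,\cdot).\tag{7}$$

Here $g$ is harmonic with covariance $-\log|1-z\bar z'|$. Thus $g(0)=0$ and $\mathbb E|\nabla g(0)|^2=2$.

Let $A_r$ be the clock of $\hat b$ in the field $Y_r$, and let $\varpi$ be the normalized clock measure on $\hat b$. The moments of $A_r$ of order in $[-\delta_0,1+\delta_0]$ are bounded uniformly in $r$. To see this, apply (F2) to both halves of $b$. The rescaling and Kahane's inequality cost powers of $|b|_\infty^{\pm1}$, which have all moments.

For harmonic $k$ with $k(0)=0$, put

$$e(r,k)=\int d\nu\ \mathbb E\big[A_r^s\,\varpi(e^{\gamma k(r\cdot)})^s\big].$$

The first identity in (7) gives

$$I(s,h)=e^{\gamma sh(0)}\int_0^{1/2}r^{\xi(s)-3}\,e(r,h-h(0))\,dr.$$

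We expand to second order in $k(r\,\cdot)$, which is $O(r\operatorname{osc}k)$. The pair $(\hat b,Y_r)$ is rotation invariant, so the linear term vanishes by the mean value property. Averaging the quadratic term over rotations gives

$$e(r,k)=e(r,0)+r^2|\nabla k(0)|^2e_1(r)+O(r^3e^{C\operatorname{osc}k}),\tag{8}$$

where

$$e_1(r)=\frac{\gamma^2}4\int d\nu\ \mathbb E\Big[A_r^s\Big(s\,\varpi(|z|^2)+s(s-1)|\varpi(z)|^2\Big)\Big].$$

The second identity in (7) gives $e_1(r)=e_1(0)+O(r)$ and $e(0,0)=\mathbb E\,e(r,g)$. By (8), the latter equals $e(r,0)+2r^2e_1(0)+O(r^3)$. Hence

$$e^{-\gamma sh(0)}I(s,h)=\frac{2^{2-\xi(s)}e(0,0)}{\xi(s)-2}+\frac{2^{-\xi(s)}e_1(0)}{\xi(s)}\big(|\nabla h(0)|^2-2\big)+\int_0^{1/2}r^{\xi(s)}\,O(e^{C\operatorname{osc}h})\,dr .$$

The last term is holomorphic in the strip, because $\operatorname{Re}\xi(s)\ge\xi(\operatorname{Re}s)>-1$. It vanishes at $s=0$, where $e(r,k)\equiv\nu(1)$.

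The second term is regular at $s=0$, because $e_1(0)$ contains a factor $s$. We define $v=2\pi\lim_{s\to0}e_1(0)/\xi(s)$. Since $\mu^{\mathbb C}(r>\frac12)=2\nu(1)$, this proves (6).

At $s=1$ we have $e(0,0)=1/2\pi$ and $\xi'(1)=2-\gamma^2/2$, which gives the residue. ∎

## 3. Scaling of the loop contributions

The volume constraint couples each loop to the whole surface. We undo this coupling by removing the mass around the root, one scale at a time, so that Lemma 2 applies. The constant term then comes from loops next to a marked point or next to a point sampled from $M$.

### 3.1 Decomposition into scales

For $n\ge0$ write $\rho=2^{-n}$, and put

$$\Sigma_n=\{x:d(x)>2\rho\},\qquad\Sigma_{-1}=\emptyset,\qquad N_n(x)=M(\Sigma\setminus B(x,\rho)).$$

For $U\in C_c^\infty((1,4))$ define the weights

$$\mathsf b_n^U(x)=1_{\Sigma_{n-1}}(x)\int_{N_{n-1}(x)}^{N_n(x)}U,\qquad \mathsf c^U_n(x)=1_{\Sigma_n\setminus\Sigma_{n-1}}(x)\,U(N_n(x)).$$

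Both are determined by the field outside $B(x,\rho)$. For $W\in C_c^\infty((1,4))$ and unmarked $x$ they telescope:

$$W(N)=\sum_{n\ge0}\big(\mathsf b_n^{W'}(x)+\mathsf c_n^W(x)\big).\tag{9}$$

Let $\mathsf d_n$ denote either weight. It is bounded, vanishes off $\Omega$, and satisfies, for every realization,

$$\int|\mathsf d_n(x)|\,dx\lesssim\rho^2.\tag{10}$$

For $\mathsf c_n$ this is a bound on the area of its support. For $\mathsf b_n$ we use $|\mathsf b_n|\lesssim\mathsf u_n$, where

$$\mathsf u_n(x)=\big(1\wedge M(B(x,2\rho))\big)\,1\{N_{n-1}(x)\le4,\ N\ge1\}.$$

Suppose $\mathsf u_n(x_0)\neq0$. Points within distance $4\rho$ of $x_0$ contribute $O(\rho^2)$ to $\int\mathsf u_n$. For the other points, $B(x,2\rho)$ lies in $\Sigma\setminus B(x_0,2\rho)$, which has mass at most $4$. By Fubini's theorem they also contribute $O(\rho^2)$.

For $x\in\Sigma_n$, use (F3) to write $\phi(x+\rho z)+Q\log\rho=X^{\mathbb D}+h$ in flat coordinates. Define

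$$R_n(x,s)=\rho^{-2}I(s,h)+\mu_x(A^s;\,\rho/2<r\le\sqrt\rho).$$

This depends only on the field in $B(x,\sqrt\rho)$. Adding a constant $c$ to the field multiplies it by $e^{\gamma sc}$.

At $c=0$, the variable $h(0)$ is Gaussian under $\mathbb P$, with mean and variance $O(n+1)$. By Koebe's distortion theorem, $\operatorname{osc}h$ has Gaussian tails uniformly in $x$ and $n$. Lemmas 1 and 2 therefore show that for any $p$ and $\epsilon$, and small $\delta$,

$$\|R_n(x,s)\|_p\lesssim\rho^{-2-\epsilon}\qquad(|\operatorname{Re}s|\le\delta).\tag{11}$$

For $y\notin B(x,\rho)$ this also holds under $\mathbf L^y$, with a factor $d(y)^{-C}$.

Hölder's inequality with large $p$ now gives the following rule. For a bounded weight $\mathsf e(x)$ which vanishes off $\Omega$ and off $\Sigma_n$, and for small $\delta$,

$$\int\mathbf L|\mathsf e|\,dx\lesssim\rho^{2+\kappa}\quad\Longrightarrow\quad\int\mathbf L|\mathsf e\,R_n|\,dx\lesssim\rho^{\kappa/2}.\tag{12}$$

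### 3.2 Scaling at a marked point

We treat two cases together.

- The point $x_*$ is one of the $x_i$, with parameters $(\alpha,\beta)=(\alpha_i,\beta_i)$, and $l=2$.
- The point $x_*$ is $y$, with $(\alpha,\beta)=(\gamma,1)$ and $l=1$. In this case $\mathbf L$ is replaced by $\mathbf L^y$, we assume $\rho^{1/4}\le d(y)/2$, and bounds carry a factor $d(y)^{-C}$.

Let $\mathcal A_n$ be the annulus $l\rho<\operatorname{dist}(x,x_*)\le2l\rho$. Put

$$\Phi_n=\int_{\mathcal A_n}R_n(x,s)\,dx,\qquad J_n(s)=\mathbf L[U(N)\,\Phi_n],$$

and define

$$\xi_*(s)=\frac{\xi(s)-\gamma\alpha s}{\beta},\qquad \mathcal E(\alpha,\beta)=v\big(\alpha+Q(\beta-1)\big)^2+\frac{1-\beta^2}6 .$$

**Lemma 3.** *For small $\delta$, $|\operatorname{Re}s|\le\delta$ and large $n$,*

$$|J_{n+1}(s)-2^{-\xi_*(s)}J_n(s)|\lesssim\rho^\kappa,\qquad \lim_{n\to\infty}J_n(0)=\frac{\log2}\beta\,\mathcal E(\alpha,\beta)\,\mathbf L[U(N)].$$

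**Proof:** Let $B=B(x_*,\rho^{1/4})$ and $N'=M(\Sigma\setminus B)$. We have $|U(N)-U(N')|\lesssim(1\wedge m(\rho^{1/4}))1_\Omega$, and $\|\Phi_n\|_2\lesssim\rho^{-\epsilon}$ by (11). By Lemma 1(b), replacing $U(N)$ by $U(N')$ in $J_n$ and $J_{n+1}$ costs $O(\rho^\kappa)$.

We also lower the cutoff in $\Phi_{n+1}$ from $\sqrt{\rho/2}$ to $\sqrt\rho/2$. By Lemma 1(c) this costs $O(\rho^{1-\epsilon})$.

Now condition on the field outside $B$. Identify $B$ with $\mathbb D$, so that the distance from $x_*$ is $\rho^{1/4}|z|^\beta$. By (F3),

$$\phi=X^{\mathbb D}-\alpha\log|z|+k$$

with $k$ harmonic, and $\|\operatorname{osc}k\|_2\lesssim1$ by Lemma 1(a).

Halving distances is the map $z\mapsto\theta z$ with $\theta=2^{-1/\beta}$. It preserves $dx\,\mu_x$. Hence the modified $\Phi_{n+1}$ equals $\Phi_n(\phi_1)$, where $\phi_1=\phi(\theta\,\cdot)+Q\log\theta$.

Write $X^{\mathbb D}(\theta\,\cdot)=\tilde X+k'$ on $\mathbb D$. Here $\tilde X$ is a Dirichlet field, $k'$ is an independent harmonic function, and $k'(0)\sim\mathcal N(0,\log\frac1\theta)$. We compare $\phi_1$ with

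$$\phi_2=\tilde X-\alpha\log|z|+k+k'(0)+(Q-\alpha)\log\theta .$$

This is a copy of $\phi$ plus an independent Gaussian constant. By homogeneity, the conditional mean of $\Phi_n(\phi_2)$ is exactly $2^{-\xi_*(s)}$ times that of $\Phi_n(\phi)$.

The difference $\phi_1-\phi_2$ is harmonic, independent of $\tilde X$, and zero at the origin. The functional $\Phi_n$ only sees the disc $|z|\le\epsilon_n$, where $\epsilon_n=C\rho^{1/(4\beta)}$. Cut the difference off smoothly between $\epsilon_n$ and $2\epsilon_n$. Its Dirichlet norm is then $\lesssim\epsilon_n(\operatorname{osc}k+\operatorname{osc}k')$. By the Cameron–Martin theorem, this also bounds the total variation distance between the two conditional laws on the small disc.

Both $\Phi_n(\phi_1)$ and $\Phi_n(\phi_2)$ have $L^2$ norm $\lesssim\rho^{-\epsilon}$ with respect to $|U(N')|\mathbf L$. Cauchy–Schwarz now gives the first claim.

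For the second claim, (6) gives

$$R_n(x,0)=\frac{v}{2\pi\rho^2}\big(|\nabla h(0)|^2-2\big)+\mu_x(\rho/2<r\le\sqrt\rho)-\mu^{\mathbb C}(r>\rho/2).$$

For each duration, the cone and the plane give equal mass to loops with $r\le\rho/2$. On the cone, loops with $r>\sqrt\rho$ have mass $O(1/\rho)$. Up to $O(1/\rho)$, the last two terms therefore equal

$$\int_0^\infty\frac{du}u\Big(K^{\rm cone}_u(x,x)-\frac1{4\pi u}\Big)=\frac{1/\beta-\beta}{12\pi\beta\,d_*^2},\qquad d_*=\operatorname{dist}(x,x_*).$$

Here we used (2) and scale invariance.

Next we compute the conditional mean of $|\nabla h(0)|^2$. In flat coordinates the singularity of $\phi$ is $-\alpha'\log d_*$, with $\alpha'=(\alpha+Q(\beta-1))/\beta$. It contributes a vector of length $|\alpha'|\rho/d_*$ to $\nabla h(0)$. The function $k$ contributes $o(1)\operatorname{osc}k$.

In the rescaled flat coordinate $\zeta$ on $B(x,\rho)$, the contribution of $X^{\mathbb D}$ to $h$ has covariance

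$$-\log|1-\zeta\bar\zeta'|-\log\Big|\frac{z(\zeta)-z(\zeta')}{\zeta-\zeta'}\Big|+\log\big|1-z(\zeta)\overline{z(\zeta')}\big| .$$

Applying $4\partial_\zeta\partial_{\bar\zeta'}$ at the origin gives $2+0+o(1)$. So $|\nabla h(0)|^2-2$ has conditional mean $\alpha'^2\rho^2/d_*^2$, up to an error which tends to zero in $L^1$. Since $\int_{\mathcal A_n}d_*^{-2}dx=2\pi\beta\log2$, the second claim follows. ∎

### 3.3 The sum over scales

**Lemma 4.** *For small $\delta$, the series*

$$\sum_n\int\mathbf L[\mathsf c_n^UR_n]\,dx\qquad\text{and}\qquad\sum_n\int\mathbf L[\mathsf b_n^UR_n]\,dx$$

*converge absolutely for $0<\operatorname{Re}s\le\delta$. They continue meromorphically to $|\operatorname{Re}s|\le\delta$ with polynomial growth. Their only possible pole is a simple pole at $0$, with respective residues*

$$\mathbf L[U(N)]\sum_i\frac{\mathcal E(\alpha_i,\beta_i)}{\gamma(Q-\alpha_i)}\qquad\text{and}\qquad\mathbf L[NU(N)]\,\frac{\mathcal E(\gamma,1)}{\gamma(Q-\gamma)} .$$

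*The function $U$ may depend holomorphically on $s$, with polynomially bounded derivatives. In the residues it is then taken at $s=0$.*

**Proof:** Suppose that holomorphic functions $T_n$ satisfy $T_{n+1}-2^{-\xi_*}T_n=O(2^{-\kappa n})$. For $0<\operatorname{Re}s\le\delta$ we have $|2^{-\xi_*}|<1$. The series $\sum T_n$ then converges absolutely, and

$$\sum_{n\ge n_0}T_n=\frac{T_{n_0}+\sum_{n\ge n_0}(T_{n+1}-2^{-\xi_*}T_n)}{1-2^{-\xi_*}}.$$

The numerator is holomorphic in the strip and equals $\lim T_n(0)$ at $s=0$. We have $\operatorname{Re}\xi_*(s)=\xi_*(\operatorname{Re}s)+\gamma^2(\operatorname{Im}s)^2/2\beta$, so for small $\delta$ the denominator vanishes only at $0$. The residue there is

$$\frac{\beta\,\lim T_n(0)}{\gamma(Q-\alpha)\log2}.$$

It remains to find such a recursion for each series.

In the first series, $\Sigma_n\setminus\Sigma_{n-1}$ is the union of the annuli $\mathcal A_n$ around the $x_i$ when $n\ge1$. By Lemma 1(b) and (12), we may replace $U(N_n(x))$ by $U(N)$ with error $O(\rho^\kappa)$. Then Lemma 3 applies to each annulus.

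In the second series we make two replacements, each allowed by (12) and Lemma 1(b).

1. We replace $\mathsf b_n^U$ by $U(N)(N_n-N_{n-1})$ on $\Sigma_{n-1}$. The difference is $\lesssim(1\wedge m(2\rho))\,\mathsf u_n$.
2. From the annulus mass $N_n-N_{n-1}$ we remove the points $y$ with $d(y)\le\rho^\eta$, where $\eta<\frac14$. The $dx$-integral of the removed weight is $\lesssim\rho^2(1\wedge m(\rho^\eta))1_\Omega$.

By Fubini's theorem and (F4), the $n$-th term becomes

$$\int_{d(y)>\rho^\eta}J_n^y(s)\,dy+O(\rho^{\kappa\eta}),$$

where $J_n^y$ is the second case of Lemma 3. The same holds for the next term, with the same domain of integration. Choose $\eta$ so small that $d(y)^{-C}\rho^\kappa\le\rho^{\kappa/2}$ on this domain, and then decrease $\delta$. Lemma 3 now gives the recursion.

At $s=0$ the recursion also shows that $J^y_n(0)$ is within $O(d(y)^{-C}\rho^\kappa)$ of its limit. We may therefore pass to the limit under the integral. Finally, $\int\mathbf L^y[U(N)]\,dy=\mathbf L[NU(N)]$. ∎

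### 3.4 Proof of the expansion

Fix $w\ge0$ in $C_c^\infty((2,3))$ with $\mathbf L[w(N)]=1$. For $f\in C_c^\infty((\frac12,2))$, formula (3) gives

$$S(t):=\int_0^\infty f(t'/t)\,H(t')\frac{dt'}{t'}=\int dx\ \mathbf L\Big[w(N)\,\mu_x\Big(f\big(\tfrac A{tN}\big)\Big)\Big].$$

Put $\hat f(s)=\int f(a)a^{-s-1}da$ and $W_s(N)=w(N)N^{-s}$. On any vertical line,

$$w(N)f\big(\tfrac A{tN}\big)=\frac1{2\pi i}\int\hat f(s)\,t^{-s}A^s\,W_s(N)\,ds .$$

We decompose the dependence on $N$ by (9), with $\mathsf d_n=\mathsf b_n^{W_s'}+\mathsf c_n^{W_s}$, and integrate term by term. This is justified below. In the $n$-th term we distinguish three ranges of $r$.

- For $r>\sqrt\rho$ we use the line $\operatorname{Re}s=-\delta$. By (10), Lemma 1(c) and Hölder's inequality, the contribution is $\lesssim t^\delta\rho^{2-2/p}\rho^{-1-\epsilon}$. These contributions sum to $O(t^\delta)$.
- For $\rho/2<r\le\sqrt\rho$ we use the line $\operatorname{Re}s=\delta$.
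- For $r\le\rho/2$ we condition on the field outside $B(x,\rho)$ and start on the line $\operatorname{Re}s=1+\delta_0$. The conditional loop integral is $\rho^{-2}I(s,h)$. Before averaging further, we move the line to $\operatorname{Re}s=\delta$.

The last step crosses the pole at $s=1$. It contributes

$$\frac{a_0\hat f(1)}t\int\mathbf L\big[\mathsf d_n\,\rho^{-2}e^{\gamma h(0)}\big]dx=\frac{a_0\hat f(1)}t\,\mathbf L\Big[\int\mathsf d_n(x)\,M(dx)\Big],\tag{13}$$

with $\mathsf d_n$ taken at $s=1$. The equality holds because $\rho^{-2}e^{\gamma h(0)}$ is the conditional intensity of $M$ at $x$.

These terms are summable, even with $|\mathsf d_n|$ in place of $\mathsf d_n$. To see this, let $B'$ be the annulus around $x$ with radii $2\rho,3\rho$ for the weight $\mathsf b_n$, and with radii $\rho,\frac32\rho$ for $\mathsf c_n$. Where the weight is nonzero, $M(B')\le4\wedge m(3\rho)$. The ratio $e^{\gamma h(0)}/M(B')$ does not depend on $c$. By scaling, Kahane's inequality and (F1), each of its positive moments is bounded uniformly in $x$ and $n$. So (10), Lemma 1 and Hölder's inequality bound the $n$-th term by $O(\rho^\kappa/t)$.

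By (9), and since $\mathbf L[NW_1(N)]=1$, the terms (13) add up to $a_0\hat f(1)/t$. We have obtained

$$S(t)=\frac{a_0\hat f(1)}t+\frac1{2\pi i}\int_{\operatorname{Re}s=\delta}\hat f(s)\,t^{-s}\sum_n\int\mathbf L[\mathsf d_nR_n]\,dx\ ds+O(t^\delta).$$

To justify the termwise integration, choose smooth compactly supported $f_1,U\ge0$ such that $f_1(a)U(N)$ dominates $w(N)f(a/N)$ and its $N$-derivative in absolute value. The $n$-th integrand is then at most $f_1(A/t)(\mathsf b_n^U+\mathsf c_n^U)$ in absolute value. The computation above and Lemma 4 apply to these nonnegative terms and show that their integrals have a finite sum.

By Lemma 4 we may move the line to $\operatorname{Re}s=-\delta$. An integration by parts gives $\mathbf L[Nw'(N)]=\int N^\sigma w'(N)\,dN=-\sigma$. Therefore

$$S(t)=\frac{a_0\hat f(1)}t+a_1\hat f(0)+O(t^\delta),\qquad a_1=\sum_i\frac{\mathcal E(\alpha_i,\beta_i)}{\gamma(Q-\alpha_i)}-\frac{\sigma\gamma v}{Q-\gamma}.\tag{14}$$

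The implied constant is bounded by a fixed $C^k$ norm of $f$.

It remains to remove the smoothing. Since $H$ decreases, (14) gives $H(t)\lesssim1/t$ for $t\le1$. The function $H$ is holomorphic for $\operatorname{Re}t>0$, and $|H(t)|\le H(\operatorname{Re}t)$. By Cauchy's estimates, every derivative of $H(t)-a_0/t-a_1$ with respect to $\log t$ is $O(1/t)$.

Take $f(e^y)=\eta^{-1}j(y/\eta)$, where $j\in C_c^\infty$ has integral one and vanishing moments of orders $1,\dots,L-1$. Taylor's formula and (14) give

$$|H(t)-a_0/t-a_1|\le C_L\big(\eta^L/t+\eta^{-k-1}t^\delta\big).$$

With $\eta=t^{\delta/(2k+2)}$ and $L$ large, this is $O(t^{\delta/2})$. The expansion is proved, with $a_1$ given by (14).

### 3.5 Computation of $a_1$

The function $H$ does not depend on the auxiliary flat metric. This determines $v$.

Take a torus with two marked points of weight zero, so that $\sigma=0$. For $\beta_1=\beta_2=1$, formula (14) gives $a_1=0$. For $\beta_1=\frac12$ and $\beta_2=\frac32$ it gives

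$$a_1=\frac1{\gamma Q}\Big(\frac{vQ^2}2-\frac1{12}\Big).$$

Hence $v=1/(6Q^2)$. Since $v$ depends only on $\gamma$, this value holds on every surface. Substituting it, we find

$$\frac{\mathcal E(\alpha,\beta)}{\gamma(Q-\alpha)}=\frac{\alpha^2}{6\gamma Q^2(Q-\alpha)}+\frac{1-\beta}{3\gamma Q}.$$

Now use $\sum(1-\beta_i)=\chi$ and $\gamma\sigma=\sum\alpha_i-Q\chi$. Formula (14) becomes

$$a_1=\chi\Big(\frac1{3\gamma Q}+\frac1{6Q(Q-\gamma)}\Big)+\frac1{6\gamma Q^2}\sum_i\Big(\frac{\alpha_i^2}{Q-\alpha_i}-\frac{\gamma\alpha_i}{Q-\gamma}\Big).$$

Since $2Q-\gamma=4/\gamma$ and $Q(Q-\gamma)=4/\gamma^2-\gamma^2/4$, this is the value stated. This completes the proof of Theorem 1. ∎

## 4. Concluding remarks

### 4.1 Large times

The exponential decay of $F$ assumed in [1] does not hold. The actual decay is still fast enough for the integrals over $T$ used there to converge at infinity.

**Theorem 2.** *For $t\ge1$ we have $H(t)-1\le Ce^{-\kappa\sqrt t}$. On the other hand, $t^{-1}\log(H(t)-1)\to0$ as $t\to\infty$.*

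**Proof:** Work at unit volume and put $\Xi=\sum_{j\ge1}\lambda_j^{-2}$. By (4), for every $k\ge1$,

$$\Xi\lesssim k^2+\sum_{j>k}j\,m(2^{-j}).$$

Lemma 1(b) gives $\langle m(\rho)\rangle_1\lesssim\rho^\kappa$. Hence $\Xi>Ck^2$ has probability $\lesssim e^{-\kappa k}$. Since $\lambda_1\ge\Xi^{-1/2}$, we have $\sum_{j\ge1}e^{-t\lambda_j}\lesssim\Xi\,e^{-t/(2\sqrt\Xi)}$ for $t\geq1$. Splitting the average at $\Xi=t$ gives the upper bound.

For the second claim, fix a disc of radius $\epsilon$ and another disc at distance at least one from it, both away from the marked points. For every realization, some function $g$ from a fixed countable family of smooth functions makes $e^{\gamma g}M$ give at least a third of its mass to each disc. By the Cameron–Martin theorem, $M$ itself does so with positive probability.

On this event a logarithmic test function gives $\lambda_1\le C/\log(1/\epsilon)$. Thus $H(t)-1\ge c_\epsilon\,e^{-Ct/\log(1/\epsilon)}$ for every small $\epsilon$. ∎

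### 4.2 The zeta function and the KPZ formula

By Theorems 1 and 2, the averaged zeta function

$$\zeta_V(s)=\Big\langle\sum_{j\ge1}\lambda_j^{-s}\Big\rangle_V=\frac{V^s}{\Gamma(s)}\int_0^\infty t^{s-1}(H(t)-1)\,dt$$

continues meromorphically to $\operatorname{Re}s>-\delta$. Its only pole is at $s=1$, and $\zeta_V(0)=a_1-1$. The averaged logarithm of the determinant can therefore be defined as $-\zeta_V'(0)$, without smoothing the field. It satisfies

$$-\zeta_V'(0)-\log V=-a_1\log V+\text{const}.$$

Formally, each Gaussian matter field contributes a factor $(\det'\Delta/V)^{-1/2}$ to the partition function $Z(V)\propto V^{\gamma_{\rm str}-3}$. For rigorous versions of this weighting with regularized fields, see [18,19]. When all insertions have weight $\gamma$, one therefore expects

$$a_1=2\,\frac{d\gamma_{\rm str}}{dD},\qquad \gamma_{\rm str}=2+\frac\chi{24}\Big(D-25-\sqrt{(25-D)(1-D)}\Big),$$

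where the second formula is the KPZ formula [20]. The value in Theorem 1 satisfies this identity exactly. Our proof never varies $D$, so this is an independent check. Table 1 lists some values for the sphere.

| $D$ | $-\infty$ | $-2$ | $0$ | $1/2$ | $4/5$ |
|---|---|---|---|---|---|
| $a_0$ | $1/(4\pi)$ | $1/(2\pi)$ | $3/(4\pi)$ | $1/\pi$ | $3/(2\pi)$ |
| $a_1$ | $1/3$ | $4/9$ | $3/5$ | $16/21$ | $12/11$ |

*Table 1: Heat trace coefficients for spherical topology. The first column is the classical limit.*

## Conclusion

For every $D<1$ we have proved that the averaged return probability has the form $a_0T^{-1}(1+O(T))$ assumed in [1], and we have computed the correction. For pure gravity on the sphere,

$$RP'_V(T)=\frac3{4\pi T}-\frac2{5V}+O\big(T^\delta V^{-1-\delta}\big).$$

Several questions remain open. Our exponent $\delta$ is not explicit, and the next term is unknown. In higher genus our estimates are not uniform in the moduli, so we have not integrated over them. We have also not studied the fluctuations of the heat trace around its average. Finally, $D=1$ is not covered. On the sphere both coefficients diverge as $D\to1$, which fits Wong's result that critical Liouville Brownian motion does not have a discrete spectrum [7].
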